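\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
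\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{The bottom of the excitation spectrum of one-dimensional Bose gases\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a one-dimensional Bose gas with a convex, strongly repulsive pair potential, for instance $g|x|^{-s}$ with $s>2$, at arbitrary density $\rho$ and coupling $g$. We prove that the least energy of an excitation of momentum $p$ is bounded below by a multiple of the distance from $p$ to $2\pi\rho\Z$, uniformly in the volume. In the thermodynamic limit this energy is a Lipschitz function of $p$, and its slope at the origin exists and equals the speed of sound given by the equation of state. For these gases, this confirms Landau's prediction of a phonon spectrum in the form conjectured by Cornean, Derezi\'nski and Zi\'n. The proof treats the Langevin dynamic of the ground state as an equation forced by white noise and homogenizes its linearization, uniformly over all states of low energy.
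\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of main results}

A Bose gas in its ground state can absorb a momentum $p$ only at the cost of some energy. Landau's theory of superfluidity~\cite{Lan} rests on the assertion that this cost is proportional to $|p|$ for small $p$, however large the system. The assertion is false for the ideal gas, where the momentum can be shared among many particles at almost no cost. It must therefore be a consequence of the interaction.

We study $N\geq2$ bosons on a circle of length $L$, with Hamiltonian
\begin{equation}\label{e.H}
H=-\frac12\sum_{j=1}^N\partial_j^2+\sum_{1\leq i<j\leq N}\ \sum_{n\in\Z}v(|x_i-x_j+nL|).
\end{equation}
The potential $v:(0,\infty)\to(0,\infty)$ is smooth. We assume that there are positive constants $\delta,c_0,C_0,C_1,\ldots$ such that
\begin{equation}\label{e.ass1}
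r^2v''(r)\geq c_0v(r)\quad\text{and}\quad |r^iv^{(i)}(r)|\leq C_iv(r)\qquad\text{for all } r>0,\ i\geq1,
\end{equation}
\begin{equation}\label{e.ass2}
v(r)\geq c_0r^{-2-\delta}\quad\text{for } r\leq1,\qquad v(r)\leq C_0r^{-1-\delta}\quad\text{for } r\geq1.
\end{equation}
The main examples are $v(r)=gr^{-s}$ with $g>0$ and $s>2$, which include the dipolar gas ($s=3$). Finite sums of repulsive powers are allowed if all exponents exceed $1$ and one exceeds $2$. We define $H$ as the Friedrichs extension from smooth symmetric functions vanishing near collisions.

For $p\in\frac{2\pi}L\Z$, let $E_{N,L}(p)$ be the lowest eigenvalue of $H$ among states of total momentum $p$, and set
\[
\omega_{N,L}(p):=E_{N,L}(p)-E_{N,L}(0).
\]
Following Cornean, Derezi\'nski and Zi\'n~\cite{CDZ}, the \emph{infimum of the excitation spectrum} at density $\rho$ is
\begin{equation}\label{e.ies}
\omega^\rho(p):=\sup_{\ep>0}\ \liminf_{N\to\infty}\ \inf\bigl\{\omega_{N,N/\rho}(p'):|p'-p|<\ep\bigr\}.
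\end{equation}
Conjecture~1.1 of~\cite{CDZ} predicts the following properties, among others, for a large class of repulsive potentials.
\begin{itemize}
\item \textit{The phonon slope.} The limit of $\omega^\rho(p)/|p|$ as $p\to0$ exists and is positive. It is expected to be the speed of sound.
\item \textit{The Landau bound.} In dimensions two and higher, $\omega^\rho(p)\geq c|p|$. In dimension one, Galilean boosts make $\omega^\rho$ periodic with period $2\pi\rho$, so the most one can hope for is $\omega^\rho(p)\geq c\dist(p,2\pi\rho\Z)$.
\item \textit{Continuity.} The function $\omega^\rho$ is continuous.
\end{itemize}
We prove these three properties for~\eqref{e.H}, without any smallness assumption.

The difficulty lies in the lower bound and in the order of the limits. Since $p$ is fixed while $L\to\infty$, the competing states may contain a number of phonons proportional to $L$. A description of the levels at height $O(1/L)$ does not reach such states. Neither does a scaling limit for correlation functions, which ignores states of small spectral weight.

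\subsection{The main results}

The first theorem is the Landau bound. It holds in every finite volume.

\begin{theorem}[The Landau bound]\label{t.landau}
Let $K\subseteq(0,\infty)$ be compact. There exists $C(v,K)<\infty$ such that, whenever $\rho=N/L\in K$ and $p\in\frac{2\pi}L\Z$,
\[
\frac1C\dist(p,2\pi\rho\Z)\leq\omega_{N,L}(p)-\frac{p^2}{2N}\leq C\dist(p,2\pi\rho\Z).
\]
\end{theorem}

The second theorem gives the sharp constant at small momentum, with no relation imposed between $p$ and $L$.

\begin{theorem}[The speed of sound]\label{t.sound}
The energy density $e(\rho):=\lim_{N\to\infty}\rho N^{-1}E_{N,N/\rho}(0)$ belongs to $C^2(0,\infty)$, and $e''>0$. Set $c_{\mathrm s}(\rho):=\sqrt{\rho e''(\rho)}$. For every $\rho,\ep>0$ there exists $p_0>0$ such that
\[
\max\Bigl\{\frac1N,\ \Bigl|\frac NL-\rho\Bigr|,\ |p|\Bigr\}\leq p_0\quad\Longrightarrow\quad\bigl|\omega_{N,L}(p)-c_{\mathrm s}(\rho)|p|\bigr|\leq\ep|p|.
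\]
\end{theorem}

The third theorem concerns the limit~\eqref{e.ies}.

\begin{theorem}[The infimum of the excitation spectrum]\label{t.ies}
For every $\rho>0$, the function $\omega^\rho$ is Lipschitz, is bounded below by a positive multiple of $\dist(\cdot,2\pi\rho\Z)$, and satisfies
\[
\lim_{p\to0}\frac{\omega^\rho(p)}{|p|}=c_{\mathrm s}(\rho)>0.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem~\ref{t.ies} gives items (1) and (4) of~\cite[Conjecture 1.1]{CDZ} for our potentials, together with the one-dimensional form of item (3). We do not prove items (2) and (5), which are the convergence of $\omega_{N,L}$ at a general momentum and the subadditivity of $\omega^\rho$.
\item The typical potential in~\cite{CDZ} has a positive Fourier transform. Ours are not integrable at the origin, although they are increasing limits of potentials of positive type. The proof uses the ordering of the particles. It does not cover penetrable bosons or higher dimensions.
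\item The lower bound in Theorem~\ref{t.landau} depends on $v$ only through the constants in the estimate $1/v''(r)\leq C(1+r)^\kappa$. Adding $\ep r^{-3}$ to the potential and letting $\ep\downarrow0$ at fixed $N$ extends it to impenetrable bosons with $v(r)=gr^{-s}$, $1<s\leq2$.
\end{enumerate}
\end{remark}

\subsection{The excitation spectrum as a homogenization problem}

Label the particles in increasing order. Then $x_j$ can be read as the height at site $j$ of an interface whose energy $V$ is convex. Write the ground state as $e^{-W}$. Once the centre of mass and the ground state energy are removed, $H$ is unitarily equivalent to minus the generator of the Langevin dynamic
\begin{equation}\label{e.langevin}
dx_j=-\partial_jW(x)\,dt+dB_j.
\end{equation}

Our starting point is the work of Armstrong and Dario~\cite{AD} on the $\nabla\phi$ model. They regard a Langevin dynamic as a nonlinear equation forced by white noise, and compare solutions with the same noise by means of linear energy estimates. The Hessian of the surface tension then appears as the homogenized coefficient of the linearized equation, because homogenization and linearization commute.

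This approach does not apply to~\eqref{e.langevin} as it stands, since the drift is unknown and nonlocal. We differentiate once more in time. The eigenvalue equation implies that
\begin{equation}\label{e.newton}
-\partial_jW(x(t))-\int_0^t\partial_jV(x(t'))\,dt'\quad\text{is a martingale}.
\end{equation}
Up to a martingale, the difference of two solutions with the same noise therefore solves an \emph{elliptic} equation in the variables $(t,j)$, with explicit coefficients. Likewise, the solution of the linearized equation $\partial_tU=-\D^2W(x)U$ minimizes, among adapted processes, the expected energy
\begin{equation}\label{e.intro.energy}
\E\int_0^\infty\sum_j\Bigl(|\partial_tU_j|^2+\sum_{m\geq1}v''(x_{j+m}-x_j)\,|U_{j+m}-U_j|^2\Bigr)dt.
\end{equation}
It is this energy that we homogenize. The ground state energy per particle takes the place of the surface tension, and the commutation of homogenization and linearization becomes the equality of the phonon slope and the speed of sound.

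\subsection{Background}

\subsubsection{The excitation spectrum of the Bose gas}

The first derivation of a phonon spectrum is the approximate one of Bogoliubov~\cite{Bog}. It was made rigorous in the mean-field regime by Seiringer~\cite{Sei}, in a joint mean-field and large-volume limit by Derezi\'nski and Napi\'orkowski~\cite{DN}, and in the Gross--Pitaevskii regime by Boccato, Brennecke, Cenatiempo and Schlein~\cite{BBCS}. In these regimes the density or the potential varies with the volume. At fixed density and potential, trial states and sum rules give upper bounds on the spectrum; see~\cite{Fey} and the review~\cite{CDZ}.

In one dimension, the excitations can be computed in the solvable models of Girardeau~\cite{Gir}, Lieb and Liniger~\cite{Lie}, and Sutherland~\cite{Sut}. The last corresponds to $s=2$. For general interactions, the accepted heuristic description is Haldane's harmonic fluid~\cite{Hal}. Benfatto and Mastropietro~\cite{BM} proved the relation between velocity and susceptibility, at the level of correlation functions, for weakly interacting lattice fermions. Agerskov, Reuvers and Solovej~\cite{ARS} obtained the ground state energy of dilute gases with general repulsion. The spectrum of the dipolar gas was studied numerically in~\cite{DOCC}. We know of no earlier proof that $\omega^\rho$ has a positive slope for a Bose gas which is not exactly solvable.

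\subsubsection{Convexity and homogenization}

The log-concavity of ground states is due to Brascamp and Lieb~\cite{BL}. Coupling interface dynamics through their noise goes back to Funaki and Spohn~\cite{FS}. The linearized operator is that of Helffer and Sj\"ostrand~\cite{HS}, and its homogenization was initiated by Naddaf and Spencer~\cite{NS}. For the $\nabla\phi$ model, Armstrong and Wu~\cite{AW} first identified the homogenized coefficient with the Hessian of the surface tension. The interpretation that we follow comes from~\cite{AD}, which builds on~\cite{AFK}.

Several other ingredients are borrowed. The property~\eqref{e.newton} is an imaginary-time form of Nelson's stochastic Newton law~\cite{Nel}. Proposition~\ref{p.riccati} is the completion of squares of linear-quadratic control~\cite{Bis}. Lemma~\ref{l.weighted} adapts Agmon's weighted estimates~\cite{Agm}, and the duality and truncation in Section~\ref{s.hom} are modelled on classical homogenization~\cite{JKO}. Differentiating eigenfunctions has been used to exploit symmetries~\cite{BC} and to estimate higher eigenvalues~\cite{BJ}. Proposition~\ref{p.descent} belongs to this family of arguments.

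\subsection{Outline of the proof}

Let $F$ be an eigenfunction of quasi-momentum $k$. Its derivative along the Fourier mode $q$ has quasi-momentum $k-q$, so differentiation removes a phonon. The energy released is measured by the Hessian $\D^2W$. If that energy is at least $b|q|$, the triangle inequality forces the energy of $F$ to be at least $b|k|$. Section~\ref{s.landau} shows that such a bound on $\D^2W$ is needed only after projection onto the states of low energy.

The Hessian dominates the energy~\eqref{e.intro.energy}. We must therefore understand the coefficients of~\eqref{e.intro.energy} when the dynamic starts from an arbitrary state of low energy. Section~\ref{s.moments} bounds their moments, which is enough for Theorem~\ref{t.landau}. Section~\ref{s.local} shows that they are close to a fixed function of the noise, whatever the state. Section~\ref{s.hom} studies the corresponding cell problem and its dual. In Section~\ref{s.sharp}, a nearly optimal dual field gives the sharp value of $b$.

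\subsection{Convention for constants}

We write $\ell=L/N$ for the mean spacing. The constants $C<\infty$ and $c>0$ depend only on $v$ and on a compact subset of $(0,\infty)$ containing the spacings under consideration. Any further dependence is indicated, usually by a subscript.

\section{Notation and preliminary results}\label{s.prelim}

This section removes the centre of mass, records the qualitative facts that justify our computations, and derives the variational formulas used later. By~\eqref{e.ass1} and~\eqref{e.ass2}, the potential is decreasing and there is an integer $\kappa\geq2+\delta$ such that
\begin{equation}\label{e.v}
|v^{(i)}(r)|\leq C_i'\,r^{-i}(r^{-1-\delta}+r^{-\kappa}),\qquad\frac1{v''(r)}\leq C(1+r)^\kappa,\qquad (v')^2\leq Cvv''.
\end{equation}

\subsection{Ordered configurations}

A configuration is a strictly increasing sequence $(x_j)_{j\in\Z}$ with $x_{j+N}=x_j+L$. We identify $\C^N$ with the $N$-periodic sequences, and $U\cdot U'$ denotes the bilinear product. For $m\geq1$, set
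\[
\nabla_mU(j):=U(j+m)-U(j),\qquad\nabla_m^*U(j):=U(j-m)-U(j),
\]
and write $\nabla=\nabla_1$. We use the notation $r_m(j):=x_{j+m}-x_j$ and $a_m(j):=v''(r_m(j))$, and call $r:=r_1$ the \emph{gaps}. Define
\[
V(x):=\sum_{j=1}^N\sum_{m\geq1}v(r_m(j)).
\]
This is the potential in~\eqref{e.H} plus the constant $N\sum_{n\geq1}v(nL)$. With $\D=(\partial_1,\ldots,\partial_N)$,
\begin{equation}\label{e.DV}
\partial_jV=\sum_{m\geq1}\nabla_m^*\bigl[v'(r_m)\bigr](j),\qquad\overline U\cdot\D^2V\,U=\sum_{j=1}^N\sum_{m\geq1}a_m(j)|\nabla_mU(j)|^2.
\end{equation}

Write $x_j=y+j\ell+u_j$ with $\sum_{j=1}^Nu_j=0$. The vector $u$ ranges over an open simplex $\Omega$, and functions on $\Omega$ are the same as functions of the gaps. Let $\Psi=e^{-W}$ be the normalized Dirichlet ground state of $-\frac12\Delta+V$ on $\Omega$, and let $N\sigma_N(\ell)$ be its energy. Confining each $x_j$ to within $\ell/4$ of $j\ell$ shows that, with an absolute constant $C$,
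\begin{equation}\label{e.sigma.bound}
0\leq\sigma_N(\ell)\leq C\ell^{-2}+\sum_{m\geq1}v(m\ell/2).
\end{equation}
Set $d\nu:=\Psi^2du$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$. Division by $\Psi$ transforms $-\frac12\Delta+V-N\sigma_N$ into
\[
\cL:=-\tfrac12\Delta+\D W\cdot\D,\qquad\langle F,\cL F\rangle=\tfrac12\|\D F\|^2.
\]
This operator has discrete spectrum. We let $\cH_\Lambda$ be the span of the eigenfunctions with eigenvalue at most $\Lambda$, and $\Pi_\Lambda$ the orthogonal projection onto it.

The relabelling $(\tau x)_j:=x_{j+1}$ increases $y$ by $\ell$ and shifts $u$. We say that $F$ has \emph{quasi-momentum} $k$ if $F\circ\tau=e^{-ik}F$. Here $k$ belongs to the group $\Gamma_N:=\frac{2\pi}N\Z/2\pi\Z$, and $|k|$ denotes its distance to $2\pi\Z$. Let $\lambda_N(k)$ be the lowest eigenvalue of $\cL$ with quasi-momentum $k$. Bosonic wave functions are the $\tau$-invariant functions of $x$. Those of momentum $p$ have the form $e^{ipy}F(u)\Psi(u)$, where $F$ has quasi-momentum $p\ell$. Hence
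\begin{equation}\label{e.reduction}
\omega_{N,L}(p)=\frac{p^2}{2N}+\lambda_N(p\ell),\qquad\frac{E_{N,L}(0)}N=\sigma_N(\ell)-\sum_{n\geq1}v(nL).
\end{equation}
For $q\in\Gamma_N$ we set $\xi_q(j):=N^{-1/2}e^{iqj}$ and $\widehat U_q:=\overline{\xi_q}\cdot U$.

\subsection{The ground state and its Langevin dynamic}

Let $\M:=\D^2W$. The eigenvalue equation reads $\frac12|\D W|^2-\frac12\Delta W=V-N\sigma_N$. Differentiating it once and twice gives the first two of the following identities, where $\cL$ acts entry by entry:
\begin{equation}\label{e.identities}
\cL\,\D W=\D V,\qquad\cL\M+\M^2=\D^2V,\qquad\D\cL F=(\cL+\M)\D F.
\end{equation}
The third follows from the definition of $\cL$. We call a smooth function on $\Omega$ \emph{tame} if it and each of its derivatives are bounded by a polynomial in $1/r_{\min}$, where $r_{\min}:=\min_jr(j)$.

\begin{lemma}\label{l.qual}
Fix $N$ and $\ell$. The following statements hold for $V$, and also for the potentials $V-\alpha r(0)$ and $V-\alpha v(r(0))$ with $|\alpha|\leq\frac12$.
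\begin{enumerate}
\item[(i)] We have $\M\geq c_N>0$ on vectors with zero sum.
\item[(ii)] The function $\D W$ is tame. Tame functions have finite moments of all orders under $\nu$, and can be integrated by parts without boundary terms.
\item[(iii)] The equation~\eqref{e.langevin} has global solutions, and the semigroup of the gaps is $P_t=e^{-t\cL}$. The vector $x(t)$ is a $1$-Lipschitz function of $x(0)$, and a $\sqrt t$-Lipschitz function of the noise in the Cameron--Martin norm. For Lipschitz $f$,
\begin{equation}\label{e.BE}
|\D P_tf|\leq P_t|\D f|.
\end{equation}
For a two-sided noise, there is a stationary gap process which is a function of the past increments.
\item[(iv)] The eigenfunctions of $\cL$ are bounded, Lipschitz and tame.
\end{enumerate}
\end{lemma}

\begin{proof}
The gaps are at most $L$, so $\D^2V\geq c_N^2$ on vectors with zero sum. By~\cite[Section 6]{BL}, if a potential with values in $(-\infty,\infty]$ is the sum of $\frac12c_N^2|u|^2$ and a convex function, then its ground state is $e^{-c_N|u|^2/2}$ times a log-concave function. This is (i).

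For bounded Lipschitz $\varphi$, the eigenvalue equation gives $\int(V-N\sigma_N)\varphi^2d\nu\leq\frac12\int|\D\varphi|^2d\nu$. Since $r_{\min}^2V\to\infty$ at the boundary, the choice $\varphi=(r_{\min}+\ep)^{-n}$ shows that $1/r_{\min}$ has all moments. In particular there are compactly supported cutoffs tending to $1$ whose gradients tend to $0$ in every $L^n(\nu)$. Next, consider a ball whose radius is a small multiple of a high power of $r_{\min}$. After rescaling, the equation for $\Psi$ on this ball has coefficients bounded in any prescribed $C^n$ norm. The Harnack and Schauder estimates then bound $\D^n\Psi/\Psi$ by a polynomial in $1/r_{\min}$. This proves (ii).

The function $W$ tends to infinity at the boundary, and $-\cL W=N\sigma_N-V-\frac12|\D W|^2$ is bounded above. The diffusion therefore never reaches the boundary. The rest of (iii) follows from (i) by subtracting two solutions. The stationary process is obtained by sending the starting time to $-\infty$.

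For (iv), take solutions started at $x$ and $x'$ with the same noise, and add to the first a drift of size $|x-x'|$ pointing towards the second. They meet before time $1$. Girsanov's theorem gives Wang's inequality~\cite{Wan},
\[
|P_1F(x)|^2\leq e^{|x-x'|^2}P_1|F|^2(x'),
\]
and shows that $P_1$ maps bounded functions to Lipschitz functions. Integrating over $x'$ in the bounded set $\Omega$, we see that eigenfunctions are bounded, hence Lipschitz. They are tame by interior estimates.
\end{proof}

The property~\eqref{e.newton} now follows from It\^o's formula and~\eqref{e.identities}. For a unit vector $G\in\cH_\Lambda$, we write $\E_G$ for the expectation when the initial gaps have law $|G|^2\nu$ and are independent of the noise. We omit the subscript when $G=1$.

\subsection{The energy of the linearized dynamic}

We set $a_0:=1$ and $\nabla_0:=\partial_t$, and evaluate the other $a_m$ along the dynamic. A \emph{control} is an adapted, absolutely continuous process $U$ in $\C^N$ such that all moments of $U$ and $\partial_tU$ are locally bounded in time. Its energy density is
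\[
\en(U)(t,j):=\sum_{m\geq0}a_m(t,j)|\nabla_mU(t,j)|^2.
\]

\begin{proposition}\label{p.riccati}
For every control $U$ and every $T>0$,
\begin{equation}\label{e.riccati}
\E_G\bigl[(\overline U\cdot\M U)(0)\bigr]+\E_G\int_0^T|\partial_tU+\M U|^2dt=\E_G\int_0^T\sum_{j=1}^N\en(U)\,dt+\E_G\bigl[(\overline U\cdot\M U)(T)\bigr].
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{e.identities}, the drift of $\M(x(t))$ is $\M^2-\D^2V$. Thus the drift of $\overline U\cdot\M U$ is
\[
|\partial_tU+\M U|^2-|\partial_tU|^2-\overline U\cdot\D^2V\,U.
\]
The stochastic integral is a martingale because $\M$ is tame and $G$ is bounded. We conclude with~\eqref{e.DV}.
\end{proof}

Now run the stationary gap process. A control $Z$ is \emph{stationary} if $Z(t)$ is a fixed function of the past increments of the noise seen from time $t$. For a tame function $A$, let $A^\perp:=A-\int A\,d\nu$ and
\[
\cS(A):=2\langle A^\perp,\cL^{-1}A^\perp\rangle.
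\]

\begin{proposition}\label{p.var}
With $Z$ ranging over the stationary controls,
\begin{align}
\cS(A)&=\sup_Z\Bigl\{2\operatorname{Re}\E\bigl[\overline{\D A}\cdot Z\bigr]-\sum_{j=1}^N\E[\en(Z)]\Bigr\},\label{e.S}\\
\sigma_N''(\ell)&=\inf_Z\frac1N\sum_{j=1}^N\sum_{m\geq0}\E\bigl[a_m|m+\nabla_mZ|^2\bigr].\label{e.sigma''}
\end{align}
Moreover, if $k\neq0$ and $|\E[\widehat Z_k]|\geq1$, then
\begin{equation}\label{e.upper}
\lambda_N(k)^2\leq\sum_{j=1}^N\E[\en(Z)].
\end{equation}
Formula~\eqref{e.S} also holds for the modified potentials of Lemma~\ref{l.qual}, with their own coefficients $a_m$.
\end{proposition}

\begin{proof}
\textit{Step 1. Proof of~\eqref{e.S}.} Let $\beta:=\partial_tZ+\M Z$. By~\eqref{e.riccati} and stationarity, $\sum_j\E[\en(Z)]=\E|\beta|^2$. If $F$ is tame, the drift of $\overline{\D F}\cdot Z$ has mean zero. By~\eqref{e.identities}, this means that
\[
\E\bigl[\overline{\D\cL F}\cdot Z\bigr]=\E\bigl[\overline{\D F}\cdot\beta\bigr].
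\]
The identity extends to $F=\cL^{-1}A^\perp$ by applying it to $\Pi_\Lambda F$ and letting $\Lambda\to\infty$. For this $F$, the expression in braces equals $\|\D F\|^2-\E|\beta-\D F|^2$, and $\|\D F\|^2=\cS(A)$. By Lemma~\ref{l.qual}(i), the equation $\partial_tZ+\M Z=\D\Pi_\Lambda F$ has a bounded stationary adapted solution. Letting $\Lambda\to\infty$ gives~\eqref{e.S}.

\smallskip
\textit{Step 2. Proof of~\eqref{e.sigma''}.} Dilate $\Omega$ to a fixed simplex. By~\eqref{e.ass1}, the quadratic forms then have a common domain and depend smoothly on $\ell$. The ground state is simple, so $\sigma_N$ is smooth and $\Psi$ is a smooth function of $\ell$ with values in the form domain. Returning to the variable $u$ and using Lemma~\ref{l.qual}(ii), we find that $\partial_\ell\Psi$ and $\partial_\ell^2\Psi$ belong to $L^2(du)$. Differentiate the eigenvalue equation twice at fixed $u$ and test against eigenfunctions. This gives the Rayleigh--Schr\"odinger formula
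\[
N\sigma_N''=\int\partial_\ell^2V\,d\nu-\cS(\partial_\ell V).
\]
Since $\partial_\ell^2V=\sum_{j,m}m^2a_m$ and $\D\partial_\ell V\cdot Z=\sum_{j,m}ma_m\nabla_mZ$, formula~\eqref{e.sigma''} follows from~\eqref{e.S}.

\smallskip
\textit{Step 3. Proof of~\eqref{e.upper}.} The function $A=\xi_k\cdot u$ has quasi-momentum $k$ and $\D A=\xi_k$. The spectral theorem gives $1=2\langle A,\cL A\rangle\geq\lambda_N(k)^2\cS(A)$. Optimizing~\eqref{e.S} over the multiples of $Z$ gives $\cS(A)\geq1/\sum_j\E[\en(Z)]$.
\end{proof}

\section{Moment estimates for states of low energy}\label{s.moments}

We control the dynamic started from any state in $\cH_\Lambda$, uniformly in time and in $N$. Section~\ref{ss.gap} gives the energy needed to deform one gap. Section~\ref{ss.exp} converts this into exponential moments. For a probability density $f$ with respect to $\nu$, we write $\cI(f):=\frac12\|\D\sqrt f\|^2$.

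\subsection{The energy needed to deform a gap}\label{ss.gap}

\begin{lemma}\label{l.gap}
For every gap $r=r(j)$ and every bounded probability density $f$,
\[
\Bigl|\int rf\,d\nu-\ell\Bigr|\leq C\bigl(\cI(f)^{1/2}+\cI(f)\bigr),\qquad\int v(r)f\,d\nu\leq C\bigl(1+\cI(f)\bigr).
\]
\end{lemma}

\begin{proof}
We may take $j=0$. Let $A=\varphi(r)$, with $\varphi(r)=r$ or $\varphi=v$. For $|\alpha|\leq\frac12$, let $\nu_\alpha$ be the ground state measure of $V-\alpha A$, and let $n(\alpha):=\int A\,d\nu_\alpha$. The ground state energy has derivative $-n(\alpha)$. Using $\sqrt f\,\Psi$ as a trial state, we obtain
\begin{equation}\label{e.trial}
\alpha\int Af\,d\nu\leq\cI(f)+\int_0^\alpha n(\alpha')\,d\alpha'.
\end{equation}
By second-order perturbation theory, $n'(\alpha)$ is the quantity $\cS(A)$ for the potential $V-\alpha A$. In~\eqref{e.S}, keep only the energy of the bond $(0,1)$, whose coefficient is at least $\frac12v''(r)$. This gives
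\[
0\leq n'(\alpha)\leq2\int\frac{\varphi'(r)^2}{v''(r)}\,d\nu_\alpha.
\]

Suppose that $A=r$, so that $n(0)=\ell$. Under $\nu_\alpha$, the variable $r$ is positive and has a log-concave law. Its moment of order $\kappa$ is thus at most $Cn(\alpha)^\kappa$, and~\eqref{e.v} yields $n'\leq C(1+n)^\kappa$. Hence $|n(\alpha)-\ell|\leq C|\alpha|$ for $|\alpha|\leq c$. The first estimate follows by optimizing~\eqref{e.trial} over $\alpha\in[-c,c]$.

Suppose that $A=v(r)$. Then $n'\leq Cn$ by~\eqref{e.v}, and $n(0)\leq\sigma_N\leq C$ by~\eqref{e.sigma.bound}. The second estimate is~\eqref{e.trial} with $\alpha=\frac12$.
\end{proof}

\subsection{Exponential moments along the dynamic}\label{ss.exp}

\begin{lemma}\label{l.weighted}
Let $h:\Omega\to\R$ be Lipschitz and let $t,\Lambda\geq0$. There is a bounded probability density $f$ such that
\[
\cI(f)\leq4\Lambda+2\int|\D h|^2f\,d\nu\qquad\text{and}\qquad\sup_{G\in\cH_\Lambda,\,\|G\|=1}\log\E_G\bigl[e^{h(x(t))}\bigr]\leq\int hf\,d\nu.
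\]
\end{lemma}

\begin{proof}
Set $g:=P_te^h$, and let $K$ be the maximum of $\int g|G|^2d\nu$ over the unit sphere of $\cH_\Lambda$. Choose a real maximizer $G$, and define
\[
f_0:=P_t(G^2),\qquad f:=K^{-1}e^hf_0,\qquad I:=\int|\D h|^2f\,d\nu.
\]
Both $f_0$ and $f$ are probability densities, so $\int hf\,d\nu=\log K+\int f\log(f/f_0)\,d\nu\geq\log K$.

By~\eqref{e.BE} and the Cauchy--Schwarz inequality,
\[
\frac{|\D g|^2}g\leq P_t\bigl(|\D h|^2e^h\bigr),\qquad\frac{|\D f_0|^2}{f_0}\leq4P_t|\D G|^2.
\]
The first inequality gives $\int G^2|\D g|^2g^{-1}d\nu\leq KI$. The function $\cL G$ belongs to $\cH_\Lambda$ and has norm at most $\Lambda$, so the definition of $K$ gives $\int gG\cL G\,d\nu\leq K\Lambda$. Therefore
\[
X:=\int g|\D G|^2d\nu=2\int gG\cL G\,d\nu-\int G\,\D G\cdot\D g\,d\nu\leq2K\Lambda+\sqrt{XKI},
\]
and $X\leq K(4\Lambda+I)$. Finally,
\[
\cI(f)=\frac18\int\Bigl|\D h+\frac{\D f_0}{f_0}\Bigr|^2f\,d\nu\leq\frac I4+\frac XK\leq4\Lambda+2I.\qedhere
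\]
\end{proof}

\begin{proposition}\label{p.moments}
Let $G\in\cH_\Lambda$ be a unit vector, and let $\|\cdot\|_n$ be the $L^n$ norm under $\E_G$. For all $n,m\geq1$, and at every point $(t,j)$ with $t\geq0$,
\begin{equation}\label{e.moments}
\|r\|_n+\|r^{-1}\|_n+m^{2+\delta}\|v'(r_m)\|_n+m^{3+\delta}\|a_m\|_n+m^{-\kappa}\|a_m^{-1}\|_n\leq C_{n,\Lambda}.
\end{equation}
Moreover, if $R\geq1$ and $\Lambda\leq1/R$, then for all $t_0\geq0$, $t\in[0,4R]$ and $|j|\leq4R$,
\begin{equation}\label{e.displacement}
\|x_j(t_0+t)-x_0(t_0)-j\ell\|_2\leq C\sqrt R.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1. The gaps.} Apply Lemma~\ref{l.weighted} with $h=r$. Then $\cI(f)\leq4\Lambda+4$, and Lemma~\ref{l.gap} gives $\E_G[e^{r}]\leq C_\Lambda$.

Next take $h=\ep_0(r+\ep)^{-\delta/2}$. By~\eqref{e.ass2}, we have $|\D h|^2\leq C\ep_0^2(1+v(r))$, and so
\[
\cI(f)\leq4\Lambda+C\ep_0^2(1+\cI(f)).
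\]
For a small fixed $\ep_0$, this gives $\cI(f)\leq C_\Lambda$, and then $\int hf\,d\nu\leq C_\Lambda$. Letting $\ep\to0$, we obtain $\E_G[\exp(\ep_0r^{-\delta/2})]\leq C_\Lambda$.

Since $r_m/m$ is an average of gaps, Jensen's inequality bounds all moments of $r_m/m$ and $m/r_m$. Together with~\eqref{e.v}, this proves~\eqref{e.moments}.

\smallskip
\textit{Step 2. The displacement.} The function $h_0(x):=\E[x_j(t)\mid x(0)=x]-x_0-j\ell$ depends only on the gaps and is $2$-Lipschitz. For any Lipschitz probability density $f$,
\[
\int h_0f\,d\nu=\int(x_j-x_0-j\ell)f\,d\nu-\frac12\int_0^t\!\!\int\partial_jP_{t'}f\,d\nu\,dt'.
\]
We bound the first term by Lemma~\ref{l.gap}. For the second we use~\eqref{e.BE} and $\int|\D f|\,d\nu\leq(8\cI(f))^{1/2}$. The result is
\[
\Bigl|\int h_0f\,d\nu\Bigr|\leq CR\bigl(\cI(f)^{1/2}+\cI(f)\bigr).
\]
Apply Lemma~\ref{l.weighted} at time $t_0$ with $h=\pm h_0/\sqrt R$. The density constructed there is Lipschitz and satisfies $\cI(f)\leq C/R$. Hence $\E_G[\exp(|h_0(x(t_0))|/\sqrt R)]\leq C$. Finally, the conditional variance of $x_j(t_0+t)$ given $x(t_0)$ is at most $t$, by Lemma~\ref{l.qual}(iii) and the Gaussian Poincar\'e inequality.
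\end{proof}

\section{The Landau bound}\label{s.landau}

Section~\ref{ss.descent} reduces a lower bound on the spectrum to a lower bound on $\M$. Section~\ref{ss.crude} proves such a bound with a constant which is not optimal, and deduces Theorem~\ref{t.landau}.

\subsection{From the Hessian to the spectrum}\label{ss.descent}

\begin{proposition}\label{p.descent}
Let $\mu:\Gamma_N\to[0,\Lambda]$ be subadditive and vanish exactly at $0$. Assume that, for every tame $U:\Omega\to\C^N$,
\begin{equation}\label{e.hessian}
\langle U,\M U\rangle\geq\sum_{q\in\Gamma_N}\mu(q)\|\Pi_\Lambda\widehat U_q\|^2.
\end{equation}
Then $\lambda_N\geq\mu$ on $\Gamma_N$.
\end{proposition}

\begin{proof}
Suppose that $\gamma:=\min_{k\neq0}\lambda_N(k)/\mu(k)<1$. Let $k$ attain the minimum, and let $F$ be an eigenfunction of quasi-momentum $k$ with eigenvalue $\lambda=\gamma\mu(k)<\Lambda$. Then $U:=\D F$ is nonzero, $\widehat U_0=0$, and $(\cL+\M-\lambda)U=0$ by~\eqref{e.identities}.

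Differentiating $F\circ\tau=e^{-ik}F$ gives $U_j\circ\tau=e^{-ik}U_{j+1}$. Thus $\widehat U_q$ and $\Pi_\Lambda\widehat U_q$ have quasi-momentum $k-q$. On functions with this quasi-momentum,
\[
\cL-\lambda\geq\gamma\mu(k-q)-\gamma\mu(k)\geq-\gamma\mu(q).
\]
On the orthogonal complement of $\cH_\Lambda$, we have $\cL-\lambda\geq\Lambda-\lambda$. Adding~\eqref{e.hessian}, we get
\[
0=\langle U,(\cL+\M-\lambda)U\rangle\geq\sum_{q\neq0}\Bigl((1-\gamma)\mu(q)\|\Pi_\Lambda\widehat U_q\|^2+(\Lambda-\lambda)\|(1-\Pi_\Lambda)\widehat U_q\|^2\Bigr).
\]
This forces $U=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t.landau}}\label{ss.crude}

The following construction is used here and in Section~\ref{s.sharp}. Given a tame $U:\Omega\to\C^N$, start the dynamic from $\nu$ and solve the linearized equation $\partial_tU=-\M U$ with initial value $U(x(0))$. Since $\M\geq0$, the solution is a control, and~\eqref{e.riccati} gives
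\begin{equation}\label{e.extension}
\int_0^\infty\sum_{j=1}^N\E[\en(U)]\,dt\leq\langle U,\M U\rangle.
\end{equation}
We project the solution onto $\cH_\Lambda$ by setting
\[
Y(t,j):=\Pi_\Lambda\,\E[U(t,j)\mid x(0)].
\]
Equivalently,
\begin{equation}\label{e.Y}
\langle G,Y(t,j)\rangle=\E\bigl[\overline{G(x(0))}\,U(t,j)\bigr]\qquad\text{for all }G\in\cH_\Lambda.
\end{equation}
Note that $\widehat Y_q(0)=\Pi_\Lambda\widehat U_q$ and $\|\partial_tY\|^2\leq\E|\partial_tU|^2$ at each point.

We also need the trace inequality for functions with values in a Hilbert space: for $b>0$ and $t_0\geq0$,
\begin{equation}\label{e.trace}
b\sum_{q\in\Gamma_N}|e^{iq}-1|\,\|\widehat Y_q(t_0)\|^2\leq\int_{t_0}^\infty\sum_{j=1}^N\bigl(\|\partial_tY\|^2+b^2\|\nabla Y\|^2\bigr)dt.
\end{equation}
It follows from Parseval's identity by integrating $\partial_t\|\widehat Y_q\|^2$ over $(t_0,\infty)$.

\begin{proposition}\label{p.crude}
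The inequality~\eqref{e.hessian} holds with $\Lambda=1$ and $\mu(q)=c|q|$.
\end{proposition}

\begin{proof}
By~\eqref{e.Y} and~\eqref{e.moments}, every unit vector $G\in\cH_1$ satisfies
\[
|\langle G,\nabla Y\rangle|^2\leq\E_G[a_1^{-1}]\,\E\bigl[a_1|\nabla U|^2\bigr]\leq C\,\E\bigl[a_1|\nabla U|^2\bigr].
\]
Hence $\|\partial_tY\|^2+c\|\nabla Y\|^2\leq\E[\en(U)]$ at each point. Combine~\eqref{e.extension} and~\eqref{e.trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.landau}]
We may assume that $c\pi\leq1$ in Proposition~\ref{p.crude}. Proposition~\ref{p.descent} then gives $\lambda_N(k)\geq c|k|$. In the other direction, \eqref{e.upper} with the constant control $Z=\xi_k$ gives
\[
\lambda_N(k)^2\leq|k|^2\sum_{m\geq1}m^2\E[a_m]\leq C|k|^2.
\]
The theorem follows from~\eqref{e.reduction}.
\end{proof}

\section{The gaps as a function of the noise}\label{s.local}

Here we show that the gaps forget the initial state and the size of the system. For $z=(t,j)\in\R\times\Z$, we let $dz$ denote integration in $t$ and summation in $j$. For an integer $R\geq2$, set $Q_R:=(-R,R)\times\{-R,\ldots,R\}$.

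\subsection{Two solutions with the same noise}

\begin{lemma}\label{l.coupling}
Let $z=(t,j)$ with $t\geq2R$. Let $x$ and $x'$ solve~\eqref{e.langevin} for two systems $(N,\ell)$ and $(N',\ell')$ with $N,N'\geq5R$, each started from a unit vector of its own space $\cH_{1/R}$. Assume that the noises are Brownian motions in a common filtration, and that they coincide at the labels within distance $2R$ of $j$. Then
\[
\fint_{z+Q_R}\E|r-r'|\leq C\theta^{1/2},\qquad\text{where }\theta:=R^{-1/2}+|\ell-\ell'|.
\]
\end{lemma}

\begin{proof}
We may take $j=0$. Let $t_0:=t-2R$, and define on $[t_0,\infty)\times\Z$
\[
w:=x-x'-\bigl(x_0(t_0)-x_0'(t_0)\bigr),\qquad g_m:=v'(r_m)-v'(r_m').
\]
Convexity gives $g_m\nabla_mw\geq0$. By Proposition~\ref{p.moments}, we have $\|g_m\|_2\leq Cm^{-2-\delta}$ everywhere and $\|w\|_2\leq CR\theta$ in $z+Q_{2R}$.

In $z+Q_{2R}$ the noise cancels, so $\partial_tw$ is the difference of the two drifts. From~\eqref{e.newton} and~\eqref{e.DV},
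\[
\tfrac12\partial_t^2\,\E[w^2]=\E\bigl[(\partial_tw)^2\bigr]+\sum_{m\geq1}\E\bigl[w\,\nabla_m^*g_m\bigr].
\]
Multiply by a cutoff $\eta\geq0$ which is supported in $z+Q_{2R}$, equals $1$ on $z+Q_{R+1}$, and satisfies $R|\nabla\eta|+R^2|\partial_t^2\eta|\leq C$. We obtain
\[
\sum_{m\geq1}\int\E\bigl[g_m\nabla_m(\eta w)\bigr]\leq\frac12\int|\partial_t^2\eta|\,\E[w^2]\leq CR^2\theta^2.
\]
On a bond $(i,i+m)$, the quantity $\nabla_m(\eta w)$ differs from $\min\{\eta(i),\eta(i+m)\}\nabla_mw$ by at most $|\nabla_m\eta|\,|w|$, where $w$ is evaluated at the endpoint with the larger value of $\eta$. Also $\int|\nabla_m\eta|\leq CmR$. Dropping the nonnegative terms with $m\geq2$, we arrive at
\[
\int_{z+Q_R}\E[g_1\nabla w]\leq CR^2\theta^2+C\sum_{m\geq1}mR\cdot R\theta\cdot m^{-2-\delta}\leq CR^2\theta.
\]
By~\eqref{e.v}, we have $|r-r'|^2\leq C(1+r+r')^\kappa g_1\nabla w$. The Cauchy--Schwarz inequality and~\eqref{e.moments} finish the proof.
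\end{proof}

\subsection{The limiting environment}

Consider independent two-sided Brownian motions $(B_j)_{j\in\Z}$, and let $\cF_t$ be generated by their increments before time $t$. We identify a function $\Phi$ of the increments with the stationary field $\Phi(t,j)$ of its translates. We call it \emph{adapted} if it is $\cF_0$-measurable. We call it \emph{local} if it is bounded and depends only on the increments in a bounded subset of $\R\times\Z$. In a system of $N$ particles, a local field is evaluated on the $N$-periodic extension of the noise.

\begin{proposition}\label{p.local}
For each $\ell>0$ there is an adapted field $\br>0$ with the following properties. Set $\ba_0:=1$ and $\ba_m(t,j):=v''\bigl(\sum_{i=0}^{m-1}\br(t,j+i)\bigr)$. These coefficients satisfy the bounds~\eqref{e.moments}. For every local $\Phi$ and every $m\geq0$,
\begin{equation}\label{e.local}
\lim_{R\to\infty}\ \sup\ \fint_{z+Q_R}\Bigl|\E_G\bigl[a_m^{\pm1}\Phi\bigr]-\E\bigl[\ba_m^{\pm1}\Phi\bigr]\Bigr|=0.
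\end{equation}
The supremum is over all systems $(N,\ell')$ with $N\geq5R$ and $|\ell'-\ell|\leq1/R$, all unit vectors $G\in\cH_{1/R}$, and all $z=(t,j)$ with $t\geq2R$.
\end{proposition}

\begin{proof}
For an interval $I\subseteq\Z$, let $r^I$ be the stationary gap process of the system $(|I|,\ell)$ driven by $(B_i)_{i\in I}$. The average
\[
\br_n(t,j):=\frac1n\sum_{I\ni j,\ |I|=n}r^I(t,j)
\]
is an adapted stationary field.

Take a system as in the statement, and drive it by $N$ consecutive Brownian motions which include those of $z+Q_{2R}$. At each point of $z+Q_R$, all but $CR$ of the intervals in the sum contain every label of $z+Q_{2R}$, and the family of these intervals does not depend on the point. Lemma~\ref{l.coupling} thus gives, for $n\geq5R$,
\begin{equation}\label{e.cauchy}
\fint_{z+Q_R}\E_G|r-\br_n|\leq CR^{-1/4}+CR/n.
\end{equation}
Use this for one fixed system and two values $n'\geq n$. By stationarity, $\E|\br_n-\br_{n'}|\leq CR^{-1/4}+CR/n$. Since $R$ is arbitrary, $\br_n$ converges in $L^1$ to an adapted field $\br$.

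By Jensen's inequality and Fatou's lemma, $\br$ and $1/\br$ have all moments, and the bounds on $\ba_m$ follow as before. Letting $n\to\infty$ in~\eqref{e.cauchy} gives $\fint_{z+Q_R}\E_G|r-\br|\leq CR^{-1/4}$. This implies~\eqref{e.local}, because $v''$ is continuous and the variables $a_m^{\pm1}$ are uniformly integrable by~\eqref{e.moments}.
\end{proof}

\section{Homogenization of the linearized dynamic}\label{s.hom}

We define the homogenized coefficient by a cell problem over adapted correctors and establish a dual bound. We then identify the coefficient with the second derivative of the energy per particle.

\subsection{Correctors and fluxes}

Let $\mathcal D$ be the real span of the variables $\int\varphi(t)\Phi(t,0)\,dt$, with $\varphi\in C_c^\infty(\R)$ and $\Phi$ local and real. Elements of $\mathcal D$ are local, and so are their time derivatives.

\begin{definition}
The \emph{homogenized coefficient} is
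\begin{equation}\label{e.ahom}
\ahom=\ahom(\ell):=\inf\Bigl\{\sum_{m\geq0}\E\bigl[\ba_m(m+\nabla_m\chi)^2\bigr]\ :\ \chi\in\mathcal D\text{ adapted}\Bigr\}.
\end{equation}
A \emph{flux of mean} $\beta\in\R$ is a sequence $J=(J_m)_{m\geq0}$ of real local fields, only finitely many of them nonzero, such that for some $\zeta\in\mathcal D$,
\begin{equation}\label{e.flux}
J_0=\nabla^*\zeta,\qquad\sum_{m\geq1}\sum_{i=0}^{m-1}J_m(t,j-i)=\beta+\partial_t\zeta(t,j).
\end{equation}
We write $J_m^\circ:=\E[J_m\mid\cF_0]$, which is again local. The \emph{cost} of $J$ is
\[
\mathcal C(J):=\sum_{m\geq0}\E\bigl[\ba_m^{-1}(J_m^\circ)^2\bigr].
\]
\end{definition}

The choice $\chi=0$ gives $\ahom\leq C$. Since $\E[1+\nabla\chi]=1$, we also have $\ahom\geq1/\E[\ba_1^{-1}]\geq c$.

\begin{lemma}\label{l.dual}
The infimum of $\mathcal C(J)$ over the fluxes of mean $1$ is at most $1/\ahom$.
\end{lemma}

\begin{proof}
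\textit{Step 1. Duality.} Let $\mathcal K$ be the Hilbert space of sequences $F=(F_m)_{m\geq0}$ of real adapted variables with $\|F\|_{\mathcal K}^2:=\sum_m\E[\ba_mF_m^2]<\infty$. A flux defines the functional $F\mapsto\sum_m\E[J_mF_m]$, whose squared norm is $\mathcal C(J)$. The functional $F\mapsto\E[F_1]$ comes from a flux of mean $1$. Its distance to the space of functionals with mean $0$ equals its norm on their common kernel $\mathcal K_0$. It is therefore enough to prove that
\begin{equation}\label{e.claim}
F\in\mathcal K_0\ \text{ and }\ \E[F_1]=1\quad\Longrightarrow\quad\|F\|_{\mathcal K}^2\geq\ahom.
\end{equation}

\smallskip
\textit{Step 2. The field $F$ is a gradient.} For $m\geq2$ and a local $\Phi$, test $F$ against the flux with $J_m=\Phi$, $J_1=-\sum_{i=0}^{m-1}\Phi(0,-i)$ and $\zeta=0$. This gives $F_m=\sum_{i=0}^{m-1}F_1(0,i)$. Testing against $J_0=\nabla^*\zeta$, $J_1=\partial_t\zeta$ gives $\partial_tF_1=\nabla F_0$. Hence there is a random function $w$ on $\R\times\Z$, absolutely continuous in time and with stationary increments, such that
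\[
\partial_tw=F_0-\E[F_0],\qquad\nabla_mw=F_m-m\quad(m\geq1).
\]
The increment $w(t,j)-w(t',j')$ is $\cF_{\max\{t,t'\}}$-measurable. The shifts in time and in the label are both ergodic, so the mean ergodic theorem gives $\E|w(z)-w(0)|=o(|z|)$.

\smallskip
\textit{Step 3. Truncation.} Let $\eta$ be a probability density supported in $Q_R\cap\{t>0\}$, with $|\partial_t\eta|+|\nabla\eta|\leq CR^{-3}$. For $\ep>0$, set $T(y):=\ep R\tanh(y/(\ep R))$ and
\[
\chi(z):=\int\eta(z-z')\,T\bigl(w(z)-w(z')\bigr)dz'.
\]
This field is bounded, stationary and adapted. When a derivative falls on $\eta$, we use $|T|\leq\ep R$. We find, for every $m\geq0$,
\[
|\nabla_m\chi-\vartheta_m\nabla_mw|\leq C\ep(1+m),
\]
where $\vartheta_m\in[0,1]$ is an average of values of $T'$. By Step~2, $\vartheta_m\to1$ in probability as $R\to\infty$. Since $\sum_mm^2\E[\ba_m]<\infty$, dominated convergence yields
\[
\limsup_{R\to\infty}\bigl\|(m+\nabla_m\chi)_{m\geq0}\bigr\|_{\mathcal K}\leq\bigl\|(F_0-\E[F_0],F_1,F_2,\ldots)\bigr\|_{\mathcal K}+C\ep\leq\|F\|_{\mathcal K}+C\ep.
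\]

It remains to approximate $\chi$ by adapted elements of $\mathcal D$. First replace it by $\int\varphi(t)\chi(t,0)\,dt$, where $\varphi$ is an approximate identity supported on negative times. Then replace $\chi$ inside this integral by its conditional expectation given the increments in a large box. In both approximations the field converges boundedly in probability and its time derivative converges in $L^2$. The energy in~\eqref{e.ahom} therefore converges, and~\eqref{e.claim} follows.
\end{proof}

\subsection{Commutation of homogenization and linearization}

\begin{proposition}\label{p.commute}
The functions $\sigma_N$ converge in $C^2_{\mathrm{loc}}(0,\infty)$ to a function $\sigma$ with $\sigma''=\ahom$. Moreover, for the systems $(N,\ell')$,
\begin{equation}\label{e.sharp.upper}
\limsup_{N\to\infty,\ \ell'\to\ell,\ 0\neq k\to0}\frac{\lambda_N(k)}{|k|}\leq\sqrt{\ahom(\ell)}.
\end{equation}
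\end{proposition}

\begin{proof}
We use the stationary gap process. In this case~\eqref{e.local} says that $\E[a_m^{\pm1}\Phi]\to\E[\ba_m^{\pm1}\Phi]$ as $N\to\infty$ and $\ell'\to\ell$. The tails of the sums over $m$ below are uniformly small by~\eqref{e.moments}.

\smallskip
\textit{Step 1. Upper bounds.} Let $\chi\in\mathcal D$ be adapted. Taking $Z=\chi$ in~\eqref{e.sigma''} and then optimizing over $\chi$ gives $\limsup\sigma_N''(\ell')\leq\ahom(\ell)$. Next, take $Z=\xi_k(1+ik\chi)$ in~\eqref{e.upper}, with $k$ represented in $(-\pi,\pi]$. We obtain
\[
\frac{\lambda_N(k)^2}{k^2}\leq\E\bigl[(\partial_t\chi)^2\bigr]+\sum_{m\geq1}\E\biggl[a_m\Bigl|\frac{e^{ikm}-1}{ik}+e^{ikm}\chi(0,m)-\chi(0,0)\Bigr|^2\biggr].
\]
The right side converges to the energy of $\chi$ in~\eqref{e.ahom}. This proves~\eqref{e.sharp.upper}.

\smallskip
\textit{Step 2. The lower bound on $\sigma_N''$.} Let $J$ be a flux of mean $1$ and $Z$ a stationary control. By~\eqref{e.flux}, periodicity and stationarity,
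\[
\frac1N\sum_{j=1}^N\sum_{m\geq0}\E\bigl[J_m(m+\nabla_mZ)\bigr]=\frac1N\sum_{j=1}^N\E\bigl[(1+\partial_t\zeta)(1+\nabla Z)+\zeta\,\partial_t\nabla Z\bigr]=1.
\]
Since $Z$ is adapted, we may replace $J_m$ by $J_m^\circ$ on the left when $N$ is large. The Cauchy--Schwarz inequality and~\eqref{e.sigma''} give
\[
1\leq\sigma_N''(\ell')\sum_{m\geq0}\E\bigl[a_m^{-1}(J_m^\circ)^2\bigr].
\]
The sum converges to $\mathcal C(J)$. Lemma~\ref{l.dual} then yields $\liminf\sigma_N''(\ell')\geq\ahom(\ell)$.

\smallskip
\textit{Step 3. The conclusion.} We have shown that $\sigma_N''(\ell')\to\ahom(\ell)$ whenever $N\to\infty$ and $\ell'\to\ell$. Hence $\ahom$ is continuous and $\sigma_N''\to\ahom$ locally uniformly. By~\eqref{e.sigma.bound}, the sequence $(\sigma_N)$ is precompact in $C^2_{\mathrm{loc}}$, and every limit point vanishes at infinity. There is at most one such function with second derivative $\ahom$.
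\end{proof}

\section{The speed of sound}\label{s.sharp}

Section~\ref{ss.sharp} improves Proposition~\ref{p.crude} to the optimal constant and proves Theorem~\ref{t.sound}. Section~\ref{ss.lip} establishes the continuity of $\omega^\rho$ and proves Theorem~\ref{t.ies}.

\subsection{The sharp bound on the Hessian and proof of Theorem~\ref{t.sound}}\label{ss.sharp}

\begin{proposition}\label{p.sharp}
Let $\ell>0$ and $0<b<\sqrt{\ahom(\ell)}$. There exist $R<\infty$ and $k_0>0$ with the following property. For every system $(N,\ell')$ with $N\geq5R$ and $|\ell'-\ell|\leq1/R$, the inequality~\eqref{e.hessian} holds with $\Lambda=1/R$ and $\mu(q)=b\min\{|q|,k_0\}$.
\end{proposition}

\begin{proof}
Fix $b<b_1<b_2<b_3<\sqrt{\ahom}$. By Lemma~\ref{l.dual}, there is a flux $J$ of mean $1$ with $\mathcal C(J)<b_3^{-2}$. We take $R$ large compared with the ranges of $J$ and $\zeta$, and with every $m$ such that $J_m\neq0$.

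Let $\eta(t,j)=\eta_1(t)\eta_2(j)$ be a product of even probability densities, supported in $Q_R$, with $\eta\leq CR^{-2}$ and $|\partial_t\eta|+|\nabla\eta|\leq CR^{-3}$. Given a tame $U$, define its extension and the projection $Y$ as in Section~\ref{ss.crude}, with $\Lambda=1/R$. Set
\[
X:=\langle U,\M U\rangle,\qquad Y^\eta:=\eta*Y.
\]
In Steps~1 and~2, we fix a point $z=(t,j)$ with $t\geq2R$.

\smallskip
\textit{Step 1. Inserting the flux.} For every compactly supported $\varphi$ which is Lipschitz in time, integration by parts gives the pathwise identity
\[
\int\bigl(\partial_t\varphi\,\nabla U+\nabla^*\varphi\,\partial_tU\bigr)=0.
\]
Take $\varphi=\eta(z-\cdot)\zeta$, use~\eqref{e.flux}, and expand $\nabla_mU$ as a sum of $m$ nearest-neighbour differences. Each term in which $\eta$ is differentiated or shifted gains a factor $1/R$. We obtain
\begin{equation}\label{e.insert}
\Bigl|\eta*\nabla U(z)-\sum_{m\geq0}\eta*(J_m\nabla_mU)(z)\Bigr|\leq\frac{C_J}R\fint_{z+Q_{2R}}\bigl(|\partial_tU|+|\nabla U|\bigr).
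\end{equation}

\smallskip
\textit{Step 2. The homogenized energy.} Let $G_0,G_1\in\cH_{1/R}$, evaluated at $x(0)$. By~\eqref{e.Y} and~\eqref{e.insert},
\[
\langle G_0,\partial_tY^\eta(z)\rangle+\langle G_1,\nabla Y^\eta(z)\rangle=\eta*\E\Bigl[\overline{(G_0+G_1J_0^\circ)}\,\partial_tU+\overline{G_1}\sum_{m\geq1}J_m^\circ\nabla_mU\Bigr](z)+\mathcal R.
\]
We replaced $J_m$ by $J_m^\circ$ because $U$ is adapted. As in Proposition~\ref{p.crude}, the bound on $a_1^{-1}$ in~\eqref{e.moments} gives
\[
|\mathcal R|\leq\frac{C_J}R\|G_1\|\Bigl(\fint_{z+Q_{2R}}\E[\en(U)]\Bigr)^{1/2}.
\]
In $z+Q_R$, the field $J_0^\circ$ has mean zero and is independent of $x(0)$. Therefore
\[
\E|G_0+G_1J_0^\circ|^2=\|G_0\|^2+\|G_1\|^2\,\E\bigl[(J_0^\circ)^2\bigr].
\]
Apply~\eqref{e.local} to $G_1/\|G_1\|$ and $\Phi=(J_m^\circ)^2$. For $R$ large, uniformly in $N$, $\ell'$, $z$ and $G_1$,
\[
\eta*\E\Bigl[|G_0+G_1J_0^\circ|^2+|G_1|^2\sum_{m\geq1}a_m^{-1}(J_m^\circ)^2\Bigr](z)\leq\|G_0\|^2+b_3^{-2}\|G_1\|^2.
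\]
We now use the Cauchy--Schwarz inequality and choose $G_0=\partial_tY^\eta(z)$ and $G_1=b_3^2\nabla Y^\eta(z)$. This gives
\[
\bigl(\|\partial_tY^\eta(z)\|^2+b_3^2\|\nabla Y^\eta(z)\|^2\bigr)^{1/2}\leq\bigl(\eta*\E[\en(U)](z)\bigr)^{1/2}+\frac{C_J}R\Bigl(\fint_{z+Q_{2R}}\E[\en(U)]\Bigr)^{1/2}.
\]
Take the $L^2$ norm over $(2R,\infty)\times\{1,\ldots,N\}$. By~\eqref{e.extension}, the right side contributes at most $(1+C_J/R)X^{1/2}$. We fix $R$ so large that also $b_2(1+C_J/R)^2\leq b_3$. Then~\eqref{e.trace} yields
\begin{equation}\label{e.trace2}
b_2\sum_q|e^{iq}-1|\,\|\widehat{Y^\eta}_q(2R)\|^2\leq X.
\end{equation}

\smallskip
\textit{Step 3. Returning to time zero.} Let $\widetilde\eta(q):=\sum_j\eta_2(j)e^{-iqj}$. We have
\[
\widehat{Y^\eta}_q(2R)=\widetilde\eta(q)\bigl(\Pi_{1/R}\widehat U_q+\mathcal R_q\bigr),\qquad\|\mathcal R_q\|\leq\int_0^{3R}\|\partial_t\widehat Y_q\|\,dt.
\]
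By~\eqref{e.extension}, $\sum_q\|\mathcal R_q\|^2\leq3RX$. Both $\widetilde\eta(q)$ and $|e^{iq}-1|/|q|$ tend to $1$ as $q\to0$. From~\eqref{e.trace2} and the triangle inequality,
\[
\Bigl(\sum_{|q|\leq k_1}|q|\,\|\Pi_{1/R}\widehat U_q\|^2\Bigr)^{1/2}\leq\Bigl(\frac{1+o(1)}{\sqrt{b_2}}+\sqrt{3Rk_1}\Bigr)X^{1/2}\qquad\text{as }k_1\to0,
\]
uniformly in $N$. Fix $k_1>0$ for which the right side is at most $(X/b_1)^{1/2}$. Use this estimate for the fraction $b/b_1$ of $X$, and Proposition~\ref{p.crude} for the remainder. We obtain
\[
X\geq b\sum_{|q|\leq k_1}|q|\,\|\Pi_{1/R}\widehat U_q\|^2+c\Bigl(1-\frac b{b_1}\Bigr)k_1\sum_{|q|>k_1}\|\Pi_{1/R}\widehat U_q\|^2.
\]
The proposition follows for every sufficiently small $k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sound}]
By~\eqref{e.reduction} and Proposition~\ref{p.commute}, the energy density is $e(\rho)=\rho\sigma(1/\rho)$. It is of class $C^2$ and, with $\ell=1/\rho$,
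\[
\rho e''(\rho)=\ell^2\sigma''(\ell)=\ell^2\ahom(\ell)>0.
\]
In Proposition~\ref{p.sharp}, decrease $k_0$ so that $bk_0\leq1/R$. The function $b\min\{|q|,k_0\}$ is subadditive, so Proposition~\ref{p.descent} gives
\[
\lambda_N(k)\geq b\min\{|k|,k_0\}.
\]
Here $b<\sqrt{\ahom(\ell)}$ is arbitrary. Together with~\eqref{e.sharp.upper}, this shows that $\lambda_N(k)/|k|\to\sqrt{\ahom(\ell)}$ as $N\to\infty$, $\ell'\to\ell$ and $k\to0$ in any manner. The theorem follows from~\eqref{e.reduction}.
\end{proof}

\subsection{Adding a phonon and proof of Theorem~\ref{t.ies}}\label{ss.lip}

\begin{lemma}\label{l.add}
For each $k\in\Gamma_N$ there are numbers $(s_q)_{q\in\Gamma_N}$ with $\sum_qs_q^2\leq C$ such that
\[
\lambda_N(k+q)\leq\lambda_N(k)+C|q|+Cs_q^2.
\]
\end{lemma}

\begin{proof}
Let $F$ be a normalized eigenfunction of quasi-momentum $k$ and eigenvalue $\lambda=\lambda_N(k)$. By Theorem~\ref{t.landau}, we have $\lambda\leq C$. Define
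\[
s_q^2:=\|\xi_q\cdot\D F\|^2+\|\xi_{-q}\cdot\D F\|^2,
\]
so that $\sum_qs_q^2=4\lambda$. Fix $q\neq0$, and write $\xi=\xi_q$, $A=\xi\cdot u$ and $y=\|F\,\xi\cdot\D W\|$.

Apply~\eqref{e.riccati} with $G=F$, $T=1/|q|$ and $U(t)=(1-|q|t)\xi$. By~\eqref{e.moments}, we have $\sum_j\E_F[\en(U)]\leq C|q|^2$, and so
\[
\int|F|^2\,\overline\xi\cdot\M\xi\,d\nu\leq C|q|.
\]
For a tame $\varphi$, integration by parts gives
\[
\Bigl|\int|F|^2\,\overline\xi\cdot(\D\varphi-2\varphi\,\D W)\,d\nu\Bigr|=\Bigl|\int\varphi\,\overline\xi\cdot\D|F|^2\,d\nu\Bigr|\leq2s_q\|\varphi F\|.
\]
With $\varphi=\xi\cdot\D W$, this reads $2y^2\leq C|q|+2s_qy$, whence $y^2\leq C|q|+s_q^2$. With $\varphi=A$, it gives $1\leq2(y+s_q)\|AF\|$.

The function $AF$ has quasi-momentum $k+q$, and $(\cL-\lambda)(AF)=F\,\xi\cdot\D W-\xi\cdot\D F$. Consequently,
\[
\lambda_N(k+q)-\lambda\leq\frac{\|(\cL-\lambda)(AF)\|}{\|AF\|}\leq2(y+s_q)^2\leq C|q|+Cs_q^2.\qedhere
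\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ies}]
The lower bound and the slope follow from Theorems~\ref{t.landau} and~\ref{t.sound} and the definition~\eqref{e.ies}.

For the Lipschitz estimate, fix $p,p'\in\R$ and $\ep>0$, and let $L=N/\rho$. Let $p_N$ minimize $\omega_{N,L}$ over the momenta at distance less than $\ep/2$ from $p$. Apply Lemma~\ref{l.add} with $k=p_N\ell$. Among the $\lfloor\sqrt N\rfloor$ momenta closest to $p'$, there is one, say $p_N'$, with $s_{p_N'\ell}^2\leq CN^{-1/2}$. Then $p_N'\to p'$ and, by~\eqref{e.reduction},
\[
\omega_{N,L}(p_N+p_N')\leq\omega_{N,L}(p_N)+C|p'|+o(1).
\]
For large $N$, the momentum $p_N+p_N'$ is at distance less than $\ep$ from $p+p'$. Taking the lower limit in $N$ and the supremum over $\ep$ gives $\omega^\rho(p+p')\leq\omega^\rho(p)+C|p'|$.
\end{proof}

\end{document}
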